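\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\id}{\mathrm{id}}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\begin{document}

\title{Symmetric powers of K3 categories and hyperk\"ahler varieties}
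\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main result}

In this paper we identify symmetric powers of the Kuznetsov component $\A_X$ of a cubic or Gushel--Mukai fourfold $X$ with twisted derived categories of hyperk\"ahler varieties.

For a K3 surface $S$ one has $\Sym^nD^b(S)\cong D^b(S^{[n]})$ (\cite{BKR}, \cite{Ha}). The category $\A_X$ is a deformation of such a $D^b(S)$, but for very general $X$ there is no surface and no Hilbert scheme. There are still hyperk\"ahler moduli spaces of objects of $\A_X$, and the problem is whether $\Sym^n\A_X$ is the derived category, suitably twisted, of those of dimension $2n$. For the Fano variety of lines on a cubic fourfold this was conjectured by Galkin, proved in special cases in \cite{BH}, and proved in general in \cite{KS}. For moduli spaces on K3 surfaces see \cite{Z}, and for moduli spaces with a rational Lagrangian fibration see \cite{HS}; the survey \cite{BMS} gives background. As far as we know, for very general $X$ no case with $n\geq 3$ and no Gushel--Mukai case was known. We settle the problem for $n=2$ and all $X$, and for every $n$ outside finitely many fibres of the period map of any family.

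The method comes from \cite{EM} and \cite{Mo}, where modules over the wreath product of $S_N$ with a $2$-Calabi--Yau algebra are deformed. There the obstruction space is shown to be small, and an equal number of trace conditions identifies the deformation locus with a linear subspace. The category $\Sym^n\A_X$ is a wreath product of the same kind. At a fourfold with $\A_X\cong D^b(S)$ we choose objects of $\Sym^n\A_X$ parametrized by $S^{[n]}$. Their obstructions lie in a line, a trace detects this line, and the trace condition is the hyperplane on which a given Mukai vector stays of Hodge type. The deformed objects are the points of the variety we want.

\subsection{K3 categories and their symmetric powers}

We work over $\C$. A \emph{fourfold} is a smooth cubic fourfold or a smooth Gushel--Mukai fourfold. The category $\A_X\subset D^b(X)$ is the right orthogonal to $\cO,\cO(1),\cO(2)$ in the first case, and to $\cO,\mathcal U^\vee,\cO(1),\mathcal U^\vee(1)$ in the second, where $\mathcal U$ is the tautological bundle. Its Serre functor is $[2]$. The group $HH_j(\A_X)$ has dimension $1,22,1$ for $j=-2,0,2$ and vanishes otherwise (see \cite{AT}, \cite{KP}).

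The topological K-theory of $\A_X$ is a lattice $\tH(X)$ isometric to $\Lambda=U^4\oplus E_8(-1)^2$. It has a Hodge structure of K3 type, whose period line corresponds to $H^{3,1}(X)$ (see \cite{AT}, \cite{PPZ}). For a cubic it contains a canonical sublattice $A_2$ of Hodge classes. A \emph{family} of fourfolds is a smooth projective morphism $\X\to B$ with the above bundles defined on $\X$; this always holds \'etale locally. The lattices $\tH(X_b)$ then form a local system. For a K3 surface, $\tH(S)$ consists of triples $(r,\lambda,s)$, with square $\lambda^2-2rs$.

\begin{defi}
The symmetric power $\Sym^n\A_X$ is the full subcategory of $D^b_{S_n}(X^n)$ of objects whose underlying complex lies in $\A_X^{\boxtimes n}$.
\end{defi}

Let $M$ be of $K3^{[n]}$-type, $n\geq 2$. Markman attaches to $M$ an $O(\Lambda)$-orbit of primitive embeddings $H^2(M,\Z)\to\Lambda$, invariant under parallel transport (\cite{Ma1}, Section 9). We have $H^2(S^{[n]},\Z)=H^2(S,\Z)\oplus\Z\delta$, where $2\delta$ is the exceptional divisor and $\delta^2=2-2n$. The orbit contains the embedding in $\tH(S)$ that is the identity on $H^2(S,\Z)$ and sends $\delta$ to $-(1,0,n-1)$. Parallel transport of $\delta/(2n-2)$ gives a class $\varepsilon_M\in H^2(M,\Q)/H^2(M,\Z)$, well defined up to sign. For projective $M$, let $\alpha_M$ be its image in
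$$\mathrm{Br}(M)=H^2(M,\Q)/\bigl(H^2(M,\Z)+\mathrm{NS}(M)_\Q\bigr).$$

\subsection{The main result}

Let $v\in\tH(X)$ be a primitive Hodge class with $v^2=2n-2\geq2$. A projective manifold $M$ of $K3^{[n]}$-type is \emph{associated} with $(X,v)$ if Markman's orbit contains a Hodge isometry $H^2(M,\Z)\cong v^\perp\subset\tH(X)$. The moduli spaces $M_\sigma(v)$, for $v$-generic stability conditions $\sigma$ in the distinguished component, are of this kind (\cite{BLM}, Section 29, and \cite{PPZ}).

\begin{defi}
The pair $(X,v)$ is \emph{good} if, for every associated $M$ and either sign of $\varepsilon_M$,
$$\Sym^n\A_X\cong D^b(M,\alpha_M^{\,n}).$$
\end{defi}

\begin{thm}\label{main}
(i) Let $\X\to B$ be a family of fourfolds over a variety, and let $v$ be a flat section of primitive Hodge classes of square $2n-2\geq 2$. Then $(X_b,v)$ is good for all $b$ outside finitely many connected locally closed subvarieties, along each of which the Hodge structure is constant.

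(ii) For each primitive $v\in A_2$, the pair $(X,v)$ is good for all but finitely many isomorphism classes of cubic fourfolds. Outside countably many isomorphism classes of cubics, it is good for every primitive Hodge class $v$ of positive square.

(iii) If $v^2=2$, then $(X,v)$ is good for every cubic or Gushel--Mukai fourfold. Thus $\Sym^2\A_X\cong D^b(M)$ for every associated $M$.
\end{thm}

Part (iii) applies to the double EPW sextics that arise as moduli spaces in \cite{PPZ}, and it contains the theorem of \cite{KS}. Part (ii) applies to the eightfold $Z$ built from twisted cubic curves, which is a space $M_\sigma(v)$ with $v\in A_2$ and $v^2=6$ (\cite{LPZ}). It gives $\Sym^4\A_X\cong D^b(Z,\alpha_Z^4)$.

\medskip
\noindent\textbf{Remark.} For $n\geq3$ we expect the exceptional sets in (i) and (ii) to be empty, but we do not prove this.

\section{Main tools for the proof of Theorem \ref{main}}

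We collect here the known results that we use, together with two lemmas.

\subsection{Special fourfolds and birational models}

Call $(X,v)$ \emph{special} if there is a Hodge class $w\in\tH(X)$ with $w^2=0$ and $(w,v)=1$.

\begin{prop}[\cite{BLM}, \cite{PPZ}]\label{special}
If $(X,v)$ is special, there are a projective K3 surface $S$ and a Fourier--Mukai equivalence $\A_X\cong D^b(S)$ under which $v=(1,0,1-n)$.
\end{prop}

Indeed, $v$ and $w$ span a hyperbolic plane, so by the cited papers $\A_X$ is the derived category of a K3 surface. After passing to a Fourier--Mukai partner we have $w=\pm(0,0,1)$. A shift and a line bundle twist then normalize $v$.

\begin{thm}\label{bir}
Let $M,M'$ be projective of $K3^{[n]}$-type.

(i) (\cite{Ma1}) They are birational if and only if there is a Hodge isometry $H^2(M,\Z)\cong H^2(M',\Z)$ compatible with Markman's orbits. Birational maps act on $H^2$ by parallel transport operators.

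(ii) (\cite{MSYZ}) If a birational map identifies $\gamma\in\mathrm{Br}(M)$ with $\gamma'\in\mathrm{Br}(M')$, then $D^b(M,\gamma)\cong D^b(M',\gamma')$.
\end{thm}

\begin{lem}\label{one}
If $\Sym^n\A_X\cong D^b(M,\alpha_M^{\pm n})$ for one associated $M$ and one sign, then $(X,v)$ is good.
\end{lem}

\begin{proof}
Derived duality, followed by mutations and a line bundle twist, gives $\A_X^{op}\cong\A_X$; in the Gushel--Mukai case one uses $\mathcal U\cong\mathcal U^\vee(-1)$. So $\Sym^n\A_X$ is equivalent to its opposite. Since $D^b(M,\gamma)^{op}\cong D^b(M,\gamma^{-1})$, the sign does not matter. Theorem \ref{bir} now gives the claim for all associated varieties.
\end{proof}

The next lemma is a variant of the density theorem of \cite{MM}.

\begin{lem}\label{dense}
In the setting of Theorem \ref{main}(i), suppose that $B$ is smooth and connected and that the Hodge structure is not constant. Then $(X_b,v)$ is special for some $b$.
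\end{lem}

\begin{proof}
Put $L=v^\perp$. Choose a disc in $B$ on which the period $x_t\in L_\C$ spans a non-constant line. The space $L_\R\cap x_0^\perp$ has signature $(1,20)$, so it is spanned by isotropic vectors. If they were all orthogonal to every $x_t$, then $x_t$ would be an isotropic vector of $\langle x_0,\bar x_0\rangle$, and its line would be constant. So for some isotropic $y\in L_\R$ the function $t\mapsto(y,x_t)$ has an isolated zero at $0$. By Hurwitz's theorem, $(y',x_t)$ has a zero for every $y'$ in an open cone $\Omega=-\Omega\subset\Lambda_\R$ around $y$.

Choose $w_0\in\Lambda$ with $w_0^2=0$ and $(w_0,v)=1$. The isotropic quadric of $L$ has rational points, so these are dense among its real points. Hence there is an isotropic $z\in L\cap\Omega$ with $(z,w_0)\neq0$. Take $a\in L$ with $(a,z)=0$ and $a^2\neq0$, and put
$$w_k=w_0+k(w_0,z)a-k(w_0,a)z-\tfrac12k^2a^2(w_0,z)z.$$
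Then $w_k\in\Lambda$, $w_k^2=0$ and $(w_k,v)=1$. For large $k$ we have $w_k\in\Omega$, so $w_k$ is a Hodge class at some point of the disc.
\end{proof}

\subsection{The Looijenga--Lunts--Verbitsky algebra}

Let $Y=S^{[n]}$. Give $\tH(Y)=\C\oplus H^2(Y,\C)\oplus\C$ the form $\lambda^2-2rs$, so that $\tH(Y)=\tH(S)_\C\oplus\C\delta$ has dimension $25$. Put $\g=\so(\tH(Y))$. For $\mu\in H^2(Y,\C)$ define $e_\mu\in\g$ by $e_\mu(r,\lambda,s)=(0,r\mu,(\lambda,\mu))$.

\begin{thm}[\cite{LL}, \cite{Ve}, \cite{Ta}]\label{llv}
The algebra $\g$ acts faithfully on $H^*(Y,\C)$, with the following properties.

(i) It contains the grading operator. The element $e_\mu$ acts by cup product with $\mu$. The subalgebra $\so(H^2(Y,\C))$ preserves degrees and acts on $H^2$ in the standard way. This subalgebra and the $e_\mu$ span the annihilator of the point class.

(ii) The subring $SH$ generated by $H^2$ is irreducible. It is spanned by the values of an equivariant map $\psi$, homogeneous of degree $n$, on the isotropic cone of $\tH(Y)$. One has $\psi(1,0,0)=1$ and $\psi(0,\lambda,0)=\lambda^n/n!$, and $\psi(0,0,1)$ is a nonzero multiple of the point class.

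(iii) The action $T^H$ of an autoequivalence $T$ of $D^b(Y)$ normalizes $\g$ and preserves $SH$.
\end{thm}

Since $25$ is odd, $T^H$ acts on $\g$ as conjugation by an isometry $g$ of $\tH(Y)$, unique up to sign. We say that $T$ \emph{induces} $g$. By Schur's lemma, $T^H\psi(z)=c\,\psi(gz)$ for a constant $c\neq0$.

\subsection{Obstructions and traces}

Let $\mathcal Z\to B$ be smooth and projective, with $B$ smooth, and let $b_0\in B$. Let $R'\to R$ be a surjection of Artinian quotients of $\cO_{B,b_0}$ whose kernel $I$ is killed by the maximal ideal. Let $E$ be a perfect complex on $\mathcal Z_R$ with restriction $E_0$ to the central fibre $Z_0$. Then $E$ extends over $R'$ if and only if a class
$$\mathrm{ob}(E)\in\Ext^2(E_0,E_0)\otimes I$$
vanishes (\cite{Li}). The same obstruction theory applies to flat families that are not proper, and it is compatible with pullback. For a finite group action, the equivariant obstruction lies in the invariants and maps to the ordinary one.

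The \emph{semiregularity map} of \cite{BF1} is, by \cite{BF2}, the trace with values in Hochschild homology:
$$\sr:\Ext^2(E_0,E_0)\to HH_{-2}(Z_0)=\bigoplus_qH^{q+2}(Z_0,\Omega^q).$$
It commutes with Fourier--Mukai functors, and its component for $q=0$ is the usual trace.

\begin{thm}[\cite{Pr}]\label{semireg}
If the flat continuation of $\mathrm{ch}(E_0)$ is of Hodge type near $b_0$, then $\sr$ annihilates $\mathrm{ob}(E)$.
\end{thm}

\section{Proof of Theorem \ref{main}}

\subsection{Homological properties of $\Sym^n\A_X$}

\begin{prop}\label{conn}
The Serre functor of $\Sym^n\A_X$ is $[2n]$. If $Y$ is a smooth projective variety and $\gamma\in\mathrm{Br}(Y)$, every fully faithful Fourier--Mukai functor $D^b(Y,\gamma)\to\Sym^n\A_X$ is an equivalence.
\end{prop}

\begin{proof}
The Serre functor is $[2]^{\boxtimes n}$, and permuting even shifts produces no sign. So every admissible subcategory is an orthogonal summand, and it suffices to show that $HH^0(\Sym^n\A_X)=\C$. We have
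$$HH^i(\Sym^n\A_X)=\Bigl(\bigoplus_{g\in S_n}\Ext^i(\id,g)\Bigr)^{S_n},$$
where the groups on the right are taken between endofunctors of $\A_X^{\boxtimes n}$. Suppose $g$ has $\ell$ cycles. By Calabi--Yau duality and the K\"unneth formula, $\Ext^i(\id,g)$ is the part of degree $2n-i$ of $HH_*(\A_X)^{\otimes\ell}$ (compare \cite{BFK}). For $i=0$ this is $\C$ if $g=1$, and zero otherwise.
\end{proof}

For $i=2$ the transpositions contribute one line to this formula. It is the counterpart of the parameter $k$ in \cite{Mo}, and of the summand $\C\delta$ of $\tH(Y)$.

\subsection{The objects to be deformed}

Let $S$ be a projective K3 surface and $Y=S^{[n]}$. Put $v=(1,0,1-n)$ and $u=(1,0,n-1)$, so that $v^\perp=H^2(S,\Z)\oplus\Z u$. Let $\theta:v^\perp\to H^2(Y,\Z)$ be the identity on $H^2(S,\Z)$, with $\theta(u)=-\delta$. Put $\beta=-n\delta/(2n-2)$.

For an equivalence $\Phi:D^b_{S_n}(S^n)\to D^b(Y)$, let
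$$\Phi^H:\tH(S)_\C^{\otimes n}\to H^*(Y,\C)$$
be the cohomological transform of $\Phi\circ\Ind$, where $\Ind F=\bigoplus_gg^*F$. For an isometric embedding $j:\tH(S)_\C\to\tH(Y)$ and $a\in\so(\tH(S)_\C)$, let $a^j\in\g$ be $jaj^{-1}$ on the image of $j$ and zero on its orthogonal. We say that $j$ \emph{belongs to} $\Phi$ if, for some $c\neq0$,
\begin{equation}\label{belongs}
\Phi^Ha=a^j\Phi^H\quad\text{for all }a,\qquad \Phi^H(x^{\otimes n})=c\,\psi(jx)\quad\text{for all isotropic }x.
\end{equation}
If $j$ belongs to $\Phi$ and $T$ induces $g$, then $gj$ belongs to $T\Phi$.

Let $p$ and $q$ be the projections of the isospectral Hilbert scheme to $S^n$ and $Y$. The functor $\Theta(F)=(q_*p^*F)^{S_n}$ is an equivalence (\cite{BKR}, \cite{Ha}, \cite{Kr}). The map $q$ is finite and flat of degree $n!$, and is simply branched along the exceptional divisor. Hence $c_1(q_*\cO)=-n!\,\delta/2$, and the anti-invariant part of $q_*\cO$ is $\cO(-\delta)$.

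The following lemma is essentially contained in \cite{Ta}, \cite{Be} and \cite{Ma2}. We prove it in the form that we need.

\begin{lem}\label{bkr}
The embedding $j=\exp(-e_\delta/2)|_{\tH(S)_\C}$ belongs to $\Theta$. Some autoequivalence $T$ of $D^b(Y)$ induces the reflection in $j(1,0,1)$.
\end{lem}

\begin{proof}
Let $\h\subset\so(\tH(S)_\C)\times\g$ be the Lie algebra of pairs $(a,b)$ with $\Theta^Ha=b\,\Theta^H$. It contains $(e_\lambda,e_\lambda)$ for $\lambda\in H^2(S)$, because the kernel of $\Theta$ is supported on the fibre product over $S^n/S_n$.

The spherical twist in $\cO_S$ acts on $\tH(S)$ by the reflection in $(1,0,1)$, which is $\tau(r,\lambda,s)=(-s,\lambda,-r)$. Its $n$-th exterior tensor power acts on $D^b_{S_n}(S^n)$ (\cite{Pl}), and through $\Theta$ it gives an autoequivalence $T_1$ of $D^b(Y)$. By Theorem \ref{llv}(iii), $\h$ is stable under conjugation by $(\tau,T_1^H)$. The $e_\lambda$ and their conjugates by $\tau$ generate $\so(\tH(S)_\C)$. So $\h$ surjects onto the first factor.

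This projection is also injective. The image of $\Theta^H$ contains the point class and, by Riemann--Roch, the classes
\begin{equation}\label{low}
e^\lambda\,\Theta^H(1)=n!\,(1+\lambda-\delta/2+\cdots),\qquad\lambda\in H^2(S).
\end{equation}
If $b$ kills the point class, then $b=b_0+e_\nu$ with $b_0\in\so(H^2(Y,\C))$. If it also kills (\ref{low}), then $b_0(\lambda-\delta/2)+\nu=0$ for all $\lambda$. So $b_0$ vanishes on a hyperplane, and therefore $b_0=0$ and $\nu=0$.

Thus $\h$ is the graph of a nonzero homomorphism $\so_{24}\to\so_{25}$. It makes $\tH(Y)$ the sum of the standard and the trivial representation. Let $j$ be an embedding of the standard one. It commutes with the $e_\lambda$, so $j(0,0,1)=r\cdot(0,0,1)$, where $r$ is the first entry of $j(1,0,0)$. Scale $j$ so that $r=1$. Then $j$ is an isometry, and $j(1,0,0)=\exp(e_\mu)(1,0,0)$ for some $\mu$. Applying the $e_\lambda$ gives $j=\exp(e_\mu)|_{\tH(S)_\C}$.

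The second equation of (\ref{belongs}) holds for $x=(0,0,1)$. It then holds for all $x$, since the spin group is transitive on nonzero isotropic vectors. For $x=(1,0,0)$ it reads $\Theta^H(1)=c\,e^\mu$, and (\ref{low}) gives $\mu=-\delta/2$.

Let $\rho$ be the reflection in the line orthogonal to the image of $j$. The isometries commuting with all $a^j$ are $\pm1$ and $\pm\rho$. So $T_1$ induces the reflection in $j(1,0,1)$, possibly multiplied by $\rho$. Let $T_2$ correspond under $\Theta$ to tensoring with the sign character. Since $T_2^H\Theta^H=\Theta^H$, it induces $1$ or $\rho$. It takes $\cO_Y$ to $\cO(-\delta)$, so $T_2^H$ does not commute with the grading operator. Hence $T_2$ induces $\rho$, and one of $T_1$, $T_2T_1$ has the required property.
\end{proof}

\begin{prop}\label{objects}
There is $P\in D^b_{S_n}(S^n\times Y)$ such that $\Phi(F)=R\pi_{Y*}\RHom(P,F)^{S_n}$ is an equivalence and the following hold.

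(i) For some $c\neq0$ and all isotropic $x\in v^\perp_\C$, we have $\Phi^H(x^{\otimes n})=c\,e^{\beta}\theta(x)^n$.

(ii) For $y\in Y$, the Mukai vector of $P_y=P|_{S^n\times y}$ is annihilated by $\so(v^\perp)$.

(iii) The rank of $P_y$ is not zero.
\end{prop}

\begin{proof}
Take $\Phi=T\circ(\otimes\,\cO(-\delta))\circ\Theta$, and let $P$ be the dual of its kernel. Extend $\tau$ to $\tH(Y)$ by the same formula. Then the restriction $j_0$ to $\tH(S)_\C$ of
$$\exp(-e_\delta/2)\circ\tau\circ\exp(-e_\delta)$$
belongs to $\Phi$. It fixes $H^2(S)$, and the three maps act on $u$ by
$$(1,0,n-1)\mapsto(1,-\delta,0)\mapsto(0,-\delta,-1)\mapsto(0,-\delta,-n).$$
Since $(-\delta,\beta)=-n$, we get $j_0=\exp(e_\beta)\circ\theta$ on $v^\perp$. This proves (i).

For $a\in\so(v^\perp)$, it follows that $a^{j_0}$ is the conjugate by $\exp(e_\beta)$ of an element of $\so(H^2(Y,\C))$. So the classes in its image have no component in $H^0(Y)$. Hence the degree zero component of $\Phi^H$ is an $\so(v^\perp)$-invariant functional. This functional is $\chi(P_y,-)$, which proves (ii).

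Finally, $j_0(0,0,1)$ has first entry $-1$. So the functional is nonzero on the point class of $S^n$, which proves (iii).
\end{proof}

\subsection{The trace condition}\label{trace}

Let $\X\to B$ and $v$ be as in Theorem \ref{main}(i), with $B$ smooth, connected and affine. Suppose that $(X_{b_0},v)$ is special, and identify $\A_{X_{b_0}}$ with $D^b(S)$ as in Proposition \ref{special}. Write $\X^n$ for the fibre power over $B$. Deforming a kernel away from such a fibre follows the pattern of \cite{HMS} and \cite{AT}, but here the variety $Y$ is deformed as a moduli space.

The categories $\Sym^n\A_{X_b}$ form a smooth and proper category over $B$. By \cite{TV}, its simple objects without negative self-extensions form a $\mathbf G_m$-gerbe over an algebraic space, locally of finite type over $B$. The $P_y$ correspond under $\Phi$ to shifted skyscraper sheaves, so they identify $Y$ with an open part of the fibre over $b_0$. Let $\W$ be a quasi-compact open subspace whose fibre over $b_0$ is $Y$.

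\begin{prop}\label{smooth}
The morphism $\W\to B$ is smooth along $Y$.
\end{prop}

\begin{proof}
Since $Y$ is smooth, it suffices to show that $\W_R$ is flat over $R$ for every Artinian quotient $R$ of $\cO_{B,b_0}$. We use induction on the length. Let $R'\to R$ have kernel $I\cong\C$, and suppose that $\W_R$ is flat, hence smooth.

Let $V\subset Y$ be an affine open set, and let $V_R\subset\W_R$ and $V_{R'}\subset\W_{R'}$ be its thickenings. The family $P|_V$ trivializes the gerbe over $V$. Since $H^2(V,\cO)=0$, it extends to a universal family $P_R$ over $V_R$. Choose a smooth lift $V'$ of $V_R$ to $R'$. The obstruction to extending $P_R$ equivariantly over $V'$ lies in
$$\Ext^2(P|_V,P|_V)^{S_n}\cong\Ext^2_{Y\times V}(\cO_\Delta,\cO_\Delta)=H^0(V,\Lambda^2T_Y),$$
where the isomorphism is given by $\Phi$.

Any two lifts $V'$ are isomorphic by a map that is the identity on $V_R$, and $P_R$ is unique up to a line bundle. So the obstruction is independent of the choices, and the local classes glue to a section
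$$o\in H^0(Y,\Lambda^2T_Y)\cong H^0(Y,\Omega_Y^2)=\C.$$

We can name a generator of this line. Let $\xi\in H^2(S^n,\cO)^{S_n}$ be nonzero. It acts on $P$, and so defines a section whose value at $y$ is $\xi\cdot\id\in\Ext^2(P_y,P_y)$. The trace of this value is $\mathrm{rk}(P_y)\,\xi$, which is nonzero by Proposition \ref{objects}(iii). So $o=\kappa\,\xi\cdot\id$ for some $\kappa\in\C$. The admissible embedding $D^b(S^n)\subset D^b(X_{b_0}^n)$ is injective on Hochschild homology. Hence $\sr(\xi\cdot\id)\neq0$ also when $P_y$ is regarded as a complex on $X_{b_0}^n$.

Choose a section of $V'\to\mathrm{Spec}\,R'$ through $y$. The restriction of $P_R$ along it is a perfect complex on $\X^n_R$ with obstruction $o(y)$. For $b$ near $b_0$, the period $x_b$ satisfies $(x_b,v)=0$. So the operator defining the Hodge decomposition of $\tH(X_b)$ lies in $\so(v^\perp_\C)$. By Proposition \ref{objects}(ii), $\mathrm{ch}(P_y)$ remains of Hodge type. Theorem \ref{semireg} gives $\sr(o(y))=0$. Therefore $\kappa=0$.

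So $P_R$ extends over $V'$. By Nakayama's lemma, the extension is still a family of simple objects of the symmetric power. It defines a morphism $V'\to V_{R'}$ that is an isomorphism modulo $I$. As $V'$ is flat over $R'$, this morphism is an isomorphism. Thus $\W_{R'}$ is flat.
\end{proof}

\subsection{The nearby fibres}

Let $M$ be projective of $K3^{[n]}$-type, and let $\mathcal G\to M$ be a $\mu_N$-gerbe. As $H^3(M,\Z)=0$, its class lies in $H^2(M,\Q)/H^2(M,\Z)$; let $\gamma$ be the image in $\mathrm{Br}(M)$. Let $P$ be a $\gamma$-twisted family of objects of $\Sym^n\A_X$, that is, an equivariant perfect complex of weight one on $X^n\times\mathcal G$ with fibres in $\Sym^n\A_X$. Its Chern character lies in $H^*(X^n\times M,\Q)$, is of Hodge type, and is locally constant in families. The functor $R\pi_*\RHom(P,-)$ therefore induces a map
$$\varphi:\tH(X)_\C^{\otimes n}\to H^*(M,\C)$$
that preserves the difference $p-q$ of Hodge indices.

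\begin{defi}\label{model}
The triple $(M,\mathcal G,P)$ is a \emph{model} for $(X,v)$ if the following hold.

(a) The twisted complex $\mathcal K$ on $M\times M$ with fibres $R\Hom(P_y,P_{y'})^{S_n}[2n]$ is a line bundle on the diagonal.

(b) There are an isometry $\theta:v^\perp\to H^2(M,\Z)$ with inverse in Markman's orbit, classes $\beta,\beta'\in H^2(M,\Q)$ representing $n\varepsilon_M$ and the class of $\mathcal G$ up to signs, and $c\neq0$, such that
$$\varphi(x^{\otimes n})=c\,e^{\beta-\beta'}\theta(x)^n\quad\text{for all isotropic }x\in v^\perp_\C.$$
\end{defi}

Condition (b) is topological, so it is preserved in connected smooth proper families.

\begin{lem}\label{modelgood}
If $(X,v)$ has a model, then it is good.
\end{lem}

\begin{proof}
Let $\Psi:D^b(M,\gamma^{-1})\to\Sym^n\A_X$ have kernel $P$. By (a), $\Psi^R\Psi(\cO_y)\cong\cO_y$ for all $y$. The unit of adjunction is nonzero on $\cO_y$, hence invertible. Skyscraper sheaves form a spanning class, so $\Psi$ is fully faithful. By Proposition \ref{conn} it is an equivalence.

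Let $x\in v^\perp_\C$ be the period of $X$, and let $\omega$ be the symplectic form of $M$. The class $\varphi(x^{\otimes n})$ has $p-q=2n$, so it is a multiple of $\omega^n$. We compare with (b). In degree $2n$ we find that $\theta(x)^n$ is a multiple of $\omega^n$. The map $\Sym^nH^2\to H^{2n}$ is injective (\cite{Ve}), so $\theta(x)$ is a multiple of $\omega$. Thus $\theta$ is a Hodge isometry, and $M$ is associated with $(X,v)$.

In degree $2n+2$ we find $\omega^n(\beta-\beta')=0$. Since $\omega^n\bar\omega\neq0$, the rational class $\beta-\beta'$ has type $(1,1)$. Hence $\gamma=\alpha_M^{\pm n}$, and Lemma \ref{one} applies.
\end{proof}

\begin{prop}\label{near}
In the setting of Section \ref{trace}, $(X_b,v)$ has a model for all $b$ in an analytic neighbourhood of $b_0$.
\end{prop}

\begin{proof}
By Proposition \ref{smooth} we may assume that $\W\to B$ is smooth. Then $H^2(\W,\mathbf G_m)$ is torsion (\cite{AM}), so there is a universal family $P$ of weight one on a $\mu_N$-gerbe $\mathcal G\to\W$.

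The diagonal of $\W$ is an immersion. Indeed, near a pair of isomorphic simple objects, the relative $R\Hom$ is a complex $\cO\to\cO^k\to\cdots$ starting in degree $0$, and the diagonal is the zero scheme of its first differential. So $\W^{an}$ is a complex manifold, possibly not Hausdorff.

For $y\neq y'$ in $Y$ we have $\Hom(P_y,P_{y'})^{S_n}=0$. By semicontinuity, $y$ and $y'$ have disjoint neighbourhoods. So $Y\times Y$ is covered by products $O\times O'$ of open sets of $\W^{an}$ that are either disjoint, or equal and Hausdorff. By compactness, the union of these products contains $\Y\times\Y$ for some open neighbourhood $\Y$ of $Y$. Then $\Y$ is Hausdorff. After shrinking, $\Y$ is smooth and proper over a polydisc $D$ around $b_0$.

The fibres $Y_b$ are small deformations of $S^{[n]}$, so they are K\"ahler. They are open in algebraic spaces, so they are Moishezon, and hence projective. By GAGA, the restrictions of $\mathcal G$ and $P$ to $Y_b$ are algebraic.

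At $b_0$ the universal family is the complex of Proposition \ref{objects}, tensored with a line bundle $\mathcal L$ of weight one. So (b) holds at $b_0$ with $\beta'=c_1(\mathcal L)$, and therefore on all of $D$.

Condition (a) holds at $b_0$ because $\Phi$ is an equivalence. After shrinking $D$, the complex $\mathcal K$ on $\Y\times_D\Y$ is then a sheaf, locally isomorphic to $\cO_Z$ for a closed subspace $Z$ whose fibre at $b_0$ is the diagonal. This subspace contains the relative diagonal, which is reduced, because no $P_y$ is zero. The relative diagonal is flat over $D$ and has the same fibre at $b_0$. By Nakayama's lemma the two agree near $b_0$, which gives (a).
\end{proof}

\subsection{Proof of parts (i) and (ii)}

Suppose first that $B$ is smooth, connected and affine, and that the Hodge structure is not constant. By Lemma \ref{dense} and Proposition \ref{near}, models exist over a nonempty analytic open set. Let $k\subset\C$ be a countable algebraically closed field over which $\X\to B$ is defined. In that open set choose a point $b$ lying over the generic point of $B_k$.

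The model at $b$, including the isomorphism in (a), is defined over a finitely generated extension of $k(B)$. So it spreads out to a family of triples satisfying (a) over a smooth connected variety $B'$ dominating $B$. Condition (b) holds at one point of $B'$, hence at all points. By Lemma \ref{modelgood}, $(X_b,v)$ is good on a dense Zariski open subset of $B$.

For general $B$, take a smooth connected affine open subset. Either the Hodge structure is constant on it, or it contains a dense open set of good points. Noetherian induction now proves (i).

For (ii), apply (i) to the family of all smooth cubic forms. By the Torelli theorem (\cite{Vo}), the cubics in a connected family with constant Hodge structure are isomorphic. This proves the first claim. The second follows in the same way, because the pairs $(X,v)$ are parametrized by countably many algebraic families (\cite{CDK}). \qed

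\subsection{Proof of part (iii)}

For $n=2$ the K\"unneth formula lets us construct suitable objects directly on every fourfold. Let $v^2=2$. Take a $v$-generic stability condition and put $M=M_\sigma(v)$. This is a hyperk\"ahler fourfold associated with $(X,v)$, and $\alpha_M^2=1$. By Lemma \ref{one} and Proposition \ref{conn}, it suffices to find a fully faithful Fourier--Mukai functor $D^b(M)\to\Sym^2\A_X$.

Let $E$ be a twisted universal family on $M$. Let $A=E\boxtimes E$, a twisted family of objects $A_m$ of $\Sym^2\A_X$.

\begin{lem}\label{monad}
After tensoring with a twisted line bundle, $A$ is untwisted and defines a functor $G:D^b(M)\to\Sym^2\A_X$ with the following property. There is $\partial\in\Hom^{-2}(G\cO,G\cO)$ such that, for all $C,C'\in D^b(M)$,
$$\Hom^*(GC,GC')=\Hom^*(C,C')\ \oplus\ \Hom^*(\cO,C')\otimes\Hom^*(C,\cO)[2],$$
where $g\otimes f$ corresponds to $G(g)\,\partial\,G(f)$.
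\end{lem}

\begin{proof}
Let $F$ be the complex on $M\times M$ with fibres $R\Hom(E_m,E_{m'})$; for K3 surfaces it was studied in \cite{Ma3}. By the K\"unneth formula, the corresponding complex for $A$ is the graded symmetric square $\Sym^2F$. Off the diagonal $\Delta$, stability shows that $F$ is a bundle of rank $2$ in degree $1$. There $\Sym^2F$ is a line bundle in degree $2$.

Near a point of $\Delta$ we have $F=[\cO a\to V\to\cO b]$ in degrees $0,1,2$, with $V$ free of rank $4$. The zero scheme of $z=da$ is $\Delta$, because $M$ is the moduli space. By Serre duality the same holds for the second differential. Both are thus given by regular sequences generating the ideal of $\Delta$. Since $d^2=0$, we get $dw=\Omega(z,w)\,b$ for a nondegenerate alternating form $\Omega$ on $V$. The complex $\Sym^2F$ is
$$\cO a^2\to aV\to\cO ab\oplus\Lambda^2V\to Vb\to\cO b^2.$$
For a suitable sign, $ab\pm\Omega^{-1}$ is a cocycle. A symplectic basis containing $z$ shows that it generates the cohomology off $\Delta$. The quotient by this cocycle is a free complex of length $4$, exact outside codimension $4$. By the acyclicity lemma its only cohomology is $\cO_\Delta$, in degree $4$.

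So $\Sym^2F$ has two cohomology sheaves: a twisted line bundle $L$ in degree $2$, and a line bundle on $\Delta$ in degree $4$. The restriction of $L$ to $m\times M$ trivializes the twist of $A$, so we may assume $A$ untwisted. As $H^1(M,\cO)=0$, we have $L=L_1\boxtimes L_2$, and Serre duality gives $L_2\cong L_1^{-1}$. After tensoring $A$ with a line bundle we may assume $L=\cO$.

The kernel of $G^RG$ is $\Sym^2F[4]$. Consider the unit map from $\cO_\Delta$ to this kernel. It is nonzero at each $m$, and $\Hom(\cO_m,\cO[2])=0$, so it induces an isomorphism in degree $0$. Hence the kernel is $\cO_\Delta\oplus\cO_{M\times M}[2]$, which is the assertion.
\end{proof}

We now omit $G$ from the notation for morphisms. Write $H^*(M,\cO)=\C[t]/t^3$. The algebra $\End^*(G\cO)$ has the basis $t^i$, $t^i\partial t^j$, where $0\leq i,j\leq2$. The next lemma gives relations of nil-Hecke type, and the cone formed after it is modelled on the Rickard complexes of \cite{CR}.

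\begin{lem}\label{rel}
After rescaling $\partial$, we have
$$\partial^2=0,\qquad\partial t\partial=\partial,\qquad\partial t^2\partial=t\partial+\partial t-1.$$
\end{lem}

\begin{proof}
For degree reasons, $\partial^2=0$, $\partial t\partial=\lambda\partial$ and $\partial t^2\partial=c+a\,t\partial+b\,\partial t$, for some scalars $\lambda,a,b,c$. Serre duality pairs degrees $-2$ and $6$ perfectly, so
$$0\neq\partial\cdot t^2\partial t^2=c\,t^2+a\,t\partial t^2.$$
Multiplying the expression for $\partial t^2\partial$ on the left by $\partial$ gives $c=-a\lambda$. Hence $a\neq0$. Multiplying it on the left by $\partial t$ gives
$$(\lambda-a)\,\partial t^2\partial=(c+b\lambda)\,\partial t.$$
So $\lambda=a=b$ and $c=-\lambda^2$. Replace $\partial$ by $\partial/\lambda$.
\end{proof}

The element $e=\partial t$ is idempotent; let $Q$ be its image in $G\cO$. Put $\eta=\partial t^2\partial t$. The relations give $\eta^2=t\partial t^2-t^2\neq0$, and show that $\End^*(Q)$ has the basis $e,\eta,\eta^2$, in degrees $0,2,4$.

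Let $g_m:\cO\to\cO_m$ and $f_m:\cO_m\to\cO[4]$ be generators with $f_mg_m=t^2$. Put $u_m=\partial f_m$. By Lemma \ref{monad}, $\Hom^*(A_m,G\cO)$ has the basis $f_m,u_m,tu_m,t^2u_m$. Since $tf_m=0$, left multiplication by $e$ sends these to
$$0,\qquad u_m,\qquad\eta u_m=tu_m-f_m,\qquad0.$$
So $\Hom^*(A_m,Q)$ has the basis $u_m,\eta u_m$, in degrees $2,4$. By duality, $\Hom^*(Q,A_m)$ has dimension $2$. It has the basis $g_me,g_m\eta$, because
\begin{equation}\label{inj}
u_m\,g_me=\eta,\qquad u_m\,g_m\eta=\eta^2.
\end{equation}

Define $P_m=\mathrm{Cone}(u_m:A_m\to Q[2])$. Up to nonzero scalars, the $f_m$ are the restrictions of one morphism $\cO_\Delta\to\cO_{M\times M}[4]$. So the $P_m$ form a family over $M$. The groups $\Hom^*(P_m,P_{m'})$ are computed by a spectral sequence whose first page is
$$\Hom^*(Q[2],A_{m'})\to\End^*(Q)\oplus\Hom^*(A_m,A_{m'})\to\Hom^*(A_m,Q[2]).$$
The first map is injective by (\ref{inj}), and the second is surjective because $u_m$ and $\eta u_m$ span its target.

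The left term has a basis in degrees $2,4$, and the right term has one in degrees $0,2$. The middle term is the sum of $\Ext^*(\cO_m,\cO_{m'})$ and the span of $e,\eta,\eta^2,g_{m'}\partial f_m$, whose degrees are $0,2,4,2$. Therefore, as graded vector spaces,
$$\Hom^*(P_m,P_{m'})\cong\Ext^*(\cO_m,\cO_{m'})\quad\text{for all }m,m'\in M.$$
By the Bondal--Orlov criterion, in the form given in \cite{LP}, the functor with kernel $P$ is fully faithful. This proves (iii), and completes the proof of Theorem \ref{main}. \qed

\end{document}
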